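\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{{\mathbb R}} \def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}}
\def\HH{{\mathbb H}} \def\CP{{\mathbb C}{\mathbb P}}
\def\calN{{\mathcal N}} \def\calM{{\mathcal M}} \def\eps{\epsilon}
\DeclareMathOperator{\PSL}{PSL}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{noTitle}[equation]{}

\begin{document}

\title{Algebraic models for finite symplectic actions on rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every symplectic action of a finite group on a rational
four-manifold is deformation equivalent to an algebraic action. We also
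prove that every closed symplectic four-orbifold with $b_1=0$ and
$c_1\cdot[\omega]>0$ is deformation equivalent to a K\"ahler orbifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite group of automorphisms of a smooth rational projective surface
preserves a K\"ahler form. So it acts symplectically on a rational
four-manifold, that is, on $S^2\times S^2$ or on a blowup $M_k$ of $\CP^2$
at $k\geq0$ points. Our subject is the converse:
\begin{quotation}
Does every finite symplectic action on a rational four-manifold come from
algebraic geometry?
\end{quotation}

\begin{Example}
The table describes three classical actions through their quotients.
\begin{center}
{\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}
\hline
manifold & group & resolved quotient & branch curve\\ \hline
$M_6$ & $\Z/3$ & $\CP^2$ & a cubic\\ \hline
$M_7$ & $\Z/2$ & $\CP^2$ & a quartic\\ \hline
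$M_8$ & $\Z/2$ & $\mathbb F_2$ & a section and a trisection\\ \hline
\end{tabular}}
\end{center}
For actions with these quotients, the question is an isotopy problem for
smooth symplectic curves. In general both the quotient and the branch curve
are singular. For instance, the quotient of $\CP^2$ by the simple group of
order $168$ is a weighted projective plane with three singular points, and
its branch curve has a cusp and a tacnode.
\end{Example}

\begin{Theorem}\label{actions}
Let a finite group $G$ act symplectically on a rational four-manifold
$(M,\omega)$. Then $\omega$ can be joined, through $G$-invariant symplectic
forms, to a K\"ahler form for a $G$-invariant complex structure. If
$H^2(M;\R)^G$ is one-dimensional, then $\omega$ itself is K\"ahler for a
$G$-invariant complex structure, and this structure is del Pezzo.
\end{Theorem}

We deduce this from a statement about orbifolds. They are effective, and
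their singular sets may contain surfaces.

\begin{Theorem}\label{orbifolds}
Let $(X,\omega)$ be a closed connected symplectic four-orbifold with
$b_1=0$ and $c_1^{\rm orb}\cdot[\omega]>0$. Then $\omega$ can be joined,
through orbifold symplectic forms, to a K\"ahler form. If $b_2=1$, then
$\omega$ itself is K\"ahler.
\end{Theorem}

\begin{Remark}
Chen, Li, and Wu \cite{CLW} single out the classification of these actions
as the fundamental problem of the subject. They prove that a $G$-minimal
action on $M_k$, $k\geq2$, either preserves a conic bundle or is monotone,
and they obtain restrictions on $G$. Algebraic models were found for cyclic
groups, and for certain metacyclic groups, acting on $\CP^2$ or on a
Hirzebruch surface; see \cite{Chen,CK}. Theorem~\ref{actions} covers all
groups and all rational surfaces, including the del Pezzo surfaces of
degree at most five. It also answers \cite[Question~2.2]{Chen}. For
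manifolds, Theorem~\ref{orbifolds} follows from work of Liu \cite{Liu} and
Ohta--Ono \cite{OO}.
\end{Remark}

To prove the two theorems, we resolve the quotient and keep track of the
curves that arise. We call an almost complex structure \textbf{tame} if some
symplectic form tames it. We write $K$ for the canonical class.

\begin{Definition}\label{def:pair}
A \textbf{pair} $(Y,D,J)$ consists of a rational four-manifold $Y$, a tame
almost complex structure $J$, and a reduced $J$-holomorphic curve $D$, such
that $J$ is integrable near the singular points of $D$.

If $D$ has simple normal crossings (\textbf{snc}), the pair is
\textbf{algebraic} if $J$ can be joined to an integrable structure through
tame structures for which $D$ is holomorphic. A general pair is algebraic if
the total transform of $D$ in its minimal embedded resolution is algebraic.

Let $\calN\subset H^2(Y;\R)$ consist of those classes in the closure of the
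forward positive cone that are non-negative on all exceptional classes and on
all components of $D$. The pair is \textbf{negative} if
$$H\cdot(2K+D)<0\quad\text{for some } H\in\calN .$$
\end{Definition}

\begin{Theorem}\label{pairs}
Every negative pair is algebraic.
\end{Theorem}

For example, the theorem applies to curves of degree at most five in $\CP^2$,
with any singularities.

\begin{Remark}
Earlier results of this type concern smooth curves of low degree
\cite{Si,ST} and rational cuspidal curves \cite{GS}.

Our strategy comes from Karshon and Kessler \cite{KK}: bring a class to
reduced form by Cremona moves, use that no holomorphic curve with $c_1\geq1$
has smaller area than a minimal exceptional class, blow down, and continue
by induction. We carry this out in the presence of the curve $D$.

Several ideas are borrowed from algebraic geometry. The use of $2K+D$ is due
to Palka \cite{Pa}. The notion of height, and the bound four for algebraic
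log del Pezzo surfaces of rank one, are due to Palka and Pe\l ka \cite{PP}.
Following an edge of the nef cone is the ``hunt'' of Keel and McKernan
\cite{KM}. Our treatment of cross-ratios is close to the dessins of Orevkov
and Degtyarev \cite{Or,De} and to Edmonds' deformation of maps to branched
coverings \cite{Ed}.
\end{Remark}

In Section~\ref{sec:deform} we show that pairs can be blown up, blown down,
and covered in families; see Lemma~\ref{paths}.

In Section~\ref{sec:rulings} we prove Theorem~\ref{pairs} when $Y$ has a
ruling whose general fibre meets $D$ at most four times; see
Proposition~\ref{height four}.

In Section~\ref{sec:minimal} we study a smallest counterexample to
Theorem~\ref{pairs}. We show that it consists of eight $(-2)$-spheres and an
anticanonical curve in $M_8$; see Proposition~\ref{smallest}.

In Section~\ref{sec:anticanonical} we exclude this last case.

In Section~\ref{sec:actions} we deduce Theorems~\ref{orbifolds}
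and~\ref{actions}.

\smallskip

We identify homology with cohomology by Poincar\'e duality. Total transforms
are reduced and contain all the exceptional curves. A \emph{$(-n)$-curve} is
an embedded $J$-holomorphic sphere of square $-n$. A class is
\emph{effective} if it is a sum, possibly empty, of classes of
$J$-holomorphic curves.

\section{Deformations of pairs}\label{sec:deform}

This section provides the tools for handling pairs as one handles algebraic
surfaces. Taming is an open and convex condition on the form, so a path of
tame structures admits a path of taming forms. The first part of the
following lemma is Thurston's argument; compare \cite{Go}.

\begin{Lemma}\label{tame}\
\begin{enumerate}
\item Let $\xi,\eta$ be closed two-forms on a closed almost complex manifold.
Suppose that $\xi(v,Jv)\geq0$ for all $v$, and that $\eta(v,Jv)>0$ whenever
$v\neq0$ and $\xi(v,Jv)=0$. Then $\xi+\eps\eta$ tames $J$ for small $\eps>0$.
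\item Let $J$ be tame. Let $q\colon Y'\to Y$ be the blowup at a point near
which $J$ is integrable, or a resolution of a finite normal cover branched
along a curve near which $J$ is integrable. Then the induced structure on
$Y'$ is tame.
\item If the structure on such a blowup is tame, then so is $J$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) follows from the compactness of the unit tangent bundle.

For (2), let $\xi$ be the pullback of a taming form. Let $\eta$ be the
curvature of a $q$-ample combination of the contracted curves, plus a large
multiple of $dd^c\sum(\rho_\alpha\circ q)\varphi_\alpha$. Here the
$\rho_\alpha$ form a partition of unity near the branch locus, and the
$\varphi_\alpha$ are strictly plurisubharmonic functions on the normal cover.
Derivatives of $\rho_\alpha\circ q$ do not contribute on $\ker dq$, so (1)
applies.

For (3), push a taming form forward. The result is a closed current, smooth
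away from the point, and at least $c|v|^2$ on $(v,Jv)$ for some $c>0$. In a
holomorphic chart, average its pullbacks by $x\mapsto x+\chi(x)a$ over small
vectors $a$, where $\chi$ is a cutoff function equal to $1$ near the point.
Near the point this is convolution by holomorphic maps. Elsewhere it is a
small perturbation. So the average is a smooth taming form.
\end{proof}

\begin{Lemma}\label{linear}
Let $J_s$, $0\leq s\leq1$, be tame structures for which an snc curve $D$ is
holomorphic. The path can be modified, keeping these properties, so that
$J_s$ is integrable near $D$, with holomorphic charts that are smooth in $s$.
An endpoint that is already integrable near $D$ can be kept fixed. If $D$ is
a $(-1)$-curve, or a disjoint union of chains of $(-2)$-curves, then its
neighbourhood can be identified, smoothly in $s$, with the standard toric
model.
\end{Lemma}

\begin{proof}
Suppose that a second structure is defined near a compact set and agrees
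with $J_s$ along it. We can insert it on a small neighbourhood: interpolate
linearly with a cutoff function and replace the resulting endomorphism $I$ by
$I(-I^2)^{-1/2}$. This change is $C^0$-small, so it preserves tameness. It also
preserves every curve that is holomorphic for both structures.

First insert the standard structure in coordinates at the nodes. Then, for
each component, choose a tubular neighbourhood that extends these coordinates
and whose derivative is complex linear along the zero section. Choose a
$\bar\partial$-operator on the normal bundle that is standard near the nodes.
The total space is a complex surface, and we insert its structure.

At an integrable endpoint, use holomorphic coordinates at the nodes. Pulling
back by fibrewise dilations joins the given germ to such a linear model
through integrable germs, without change near the nodes. In the toric cases,
use instead embeddings of the toric model whose derivatives are complex linear
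along $D$. These choices form a connected set, and at an integrable endpoint
they include a holomorphic one.
\end{proof}

The same construction, for a single $J$, makes $J$ integrable near one smooth
curve. It leaves $J$ unchanged near finitely many points where it is already
integrable. Other curves that cross the given one transversally stay
holomorphic if we take them to be fibres of the tubular neighbourhood.

\begin{Lemma}\label{paths}
A path as in Lemma~\ref{linear} induces a path of tame structures on each of
the following manifolds, for which the preimage or image of $D$ is holomorphic:
\begin{enumerate}
\item the blowup at a point;
\item the blowdown of a $(-1)$-curve in $D$, if the image of $D$ is snc;
\item the minimal resolution of a finite normal cover branched along $D$.
\end{enumerate}
At integrable endpoints these are the usual complex constructions. Parts (1)
and (2) also hold equivariantly for a finite group.
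\end{Lemma}

\begin{proof}
Use the charts of Lemma~\ref{linear}, and insert a chart in the same way at
a point outside $D$. In (2), use the model $\mathcal O(-1)$, with the at most
two neighbouring branches as fibres. In (3), the cover and its resolution are
toric in the charts. So in each case we get a smooth family of manifolds with
snc curves, which we trivialize over $[0,1]$. Lemma~\ref{tame} gives
tameness. All the choices can be made invariant.
\end{proof}

Consequently, a pair is algebraic if and only if its total transform under a
blowup is algebraic. A subcurve of an algebraic pair is algebraic. We may also
deform $J$ through tame structures that preserve $D$ and are fixed near its
singular points.

\begin{noTitle}[\textbf{Generic structures}]\label{generic}
We use two standard facts.
\begin{enumerate}
\item If $G$ is an integral class with $G\cdot(G-K)\geq0$, then $G$ or $K-G$
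is effective. This follows from Taubes' theorem and the wall crossing formula
\cite{Ta,LL}. Exceptional classes are effective.
\item For generic $J$ that preserves $D$, an irreducible curve that is not in
$D$ has non-negative square or is a $(-1)$-curve. This follows from the index
and adjunction formulas.
\end{enumerate}
So, for generic $J$, a class in the closed forward cone belongs to $\calN$
exactly if it is non-negative on all curves. In particular, pullback under a
blowup takes $\calN$ into $\calN$, and the total transform of a negative pair
is negative. Inside the open positive cone, $\calN$ is locally polyhedral, by
the properness argument of \cite[Lemma~2.3]{KK}.
\end{noTitle}

A \textbf{ruling class} is a class $f\in\calN$ that Cremona moves take to
$L-E_1$, or that is the class of a factor of $S^2\times S^2$. Here, as in
\cite{KK}, $L$ is the class of a line and the $E_i$ are the exceptional
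divisors. The \textbf{height} of $f$ is $D\cdot f$.

\begin{Lemma}\label{isotropic}
If $f\in\calN$, $f^2=0$, and $K\cdot f<0$, then $f$ is a multiple of a ruling
class.
\end{Lemma}

\begin{proof}
For $b_2\leq3$ this is immediate from the list of exceptional classes.
Otherwise, $f-\eps K$ lies in the forward positive cone for small $\eps>0$.
By \cite[Lemma~2.9]{KK}, Cremona moves bring it to reduced form. These moves
fix $K$, and adding a multiple of $K$ does not affect being reduced. So they
take $f$ to a vector $(\lambda;\delta_1,\delta_2,\ldots)$ with
$\delta_1\geq\delta_2\geq\cdots\geq0$ and
$\lambda\geq\delta_1+\delta_2+\delta_3$. Then
$$0=f^2\geq\lambda^2-\delta_1^2-\delta_2^2-\delta_3\sum_{i\geq3}\delta_i
\geq 2(\delta_1\delta_2-\delta_3^2)-\delta_3\,K\cdot f .$$
Hence $\delta_2=\delta_3=0$ and $\lambda=\delta_1$.
\end{proof}

\section{Rulings of small height}\label{sec:rulings}

Our aim in this section is the following case of Theorem~\ref{pairs}.

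\begin{Proposition}\label{height four}
A negative pair that has a ruling class of height at most four is algebraic.
\end{Proposition}

\begin{noTitle}[\textbf{Fibred pairs}]\label{fibred}
We call $(Y,D,J)$ \emph{fibred} if there are a smooth map $\pi\colon Y\to S^2$
with holomorphic fibres, generically spheres, and finitely many \emph{special}
points in $S^2$, with the following properties. Near the special fibres, $J$ is
integrable and $\pi$ is holomorphic. Away from them, $\pi$ is a submersion and
$D$ is transverse to the fibres. We write $T$ for the horizontal part of $D$.

Such a $J$ is automatically tame. Indeed, contract to an $S^2$-bundle, apply
Lemma~\ref{tame}(1) with $\xi$ pulled back from the base, and blow up again.
Two such structures with the same $\pi$ and $D$ that agree near the special
fibres are joined by a path of such structures. To see this, interpolate the
vertical structure, the quotient structure, and an invariant complement that
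is tangent to $T$.
\end{noTitle}

\begin{Lemma}\label{prepare}
Let $f$ be a ruling class. After blowing up and deforming $J$, we may assume
that $D$ is snc, that the pair is fibred with fibre class $f$, that $T$ is
smooth, and that each special fibre $F$ has one of two forms:
\begin{enumerate}
\item $F$ is irreducible, is not in $D$, and has exactly one tangency with
$T$, which is simple;
\item $D\cup F$ is snc, and the components of $F$ outside $D$ are
$(-1)$-curves.
\end{enumerate}
\end{Lemma}

\begin{proof}
Blow up until $D$ is snc and its components that meet $f$ are disjoint. This
does not change the height. For generic $J$, the class $f$ is non-negative on
all curves. So its holomorphic representatives are trees of embedded spheres,
finitely many of them are reducible, and they fibre $Y$ \cite{Mc,LZ}. The
components of the fibres span $f^\perp$. The stated transversality properties
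fail only in codimension two, so we may assume them.

Make $J$ integrable near the fibres of the second form. No new reducible
fibre appears, since the old components span $f^\perp$. Near these fibres,
$\pi$ is now holomorphic.

At a tangency, take a base coordinate $t$ and a fibrewise holomorphic
coordinate $w$ in which $J$ is standard at the point. Then $T$ is given by
$t=cw^2+O(|w|^3)$ with $c\neq0$. Cut off the error term on a small disc. The
defect in the Cauchy--Riemann equation is $O(|w|^2)$, and the angle between
$T$ and the fibres is of order $|w|$. So a $C^0$-small change of $J$ makes it
standard near the point and keeps $T$ and the fibres holomorphic. Along the
rest of this fibre, interpolate as in paragraph~\ref{fibred}.
\end{proof}

If the height is at most three, we are done. Over the complement of the
special points we have a bundle of Riemann spheres with at most three marked
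points. Choose a complex structure on the base, and a $\bar\partial$-connection
with values in M\"obius vector fields that preserves the marked points, both
extending the given data near the special points. Over a curve, these define
an integrable structure, and paragraph~\ref{fibred} applies.

\begin{noTitle}[\textbf{The classifying map}]
From now on the height is four. The four points of $T$ in a fibre have a
$j$-invariant, which is meromorphic near the special points. A pole of order
$m$ is a \emph{cusp of width $m$}. Let $N$ be the sum of the widths.

At any other special point, the monodromy of the four-pointed sphere has order
$r\leq4$. Near that fibre, $Y$ is bimeromorphic to
$Q=(\text{disc}\times\CP^1)/\mu_r$, where $T$ lifts to four disjoint sections
and $\mu_r$ rotates the central fibre faithfully. We call the central fibre of
$Q$ the \emph{main component}. The image of the monodromy in $\PSL_2(\Z)$ has
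order $1$, $2$, or $3$. In the last two cases we speak of a \emph{cone point}.

Let $O$ be the base minus the cusps, as an orbifold with these cone points.
The family gives a smooth orbifold map $\tau\colon O\to\HH/\PSL_2(\Z)$, that
is, a map from the universal cover of $O$ to the upper half plane that is
equivariant for the monodromy.
\end{noTitle}

\begin{Lemma}\label{change}
Let $\tau_1$ have the same monodromy as $\tau$, agree with $\tau$ near the
cusps, and be holomorphic near the other special points. After blowups, the
fibred pair can be deformed so that its classifying map is $\tau_1$. If $\tau_1$
is holomorphic on an open set, for some extension of the complex structure
given near the special points, then $J$ can be made integrable over any
compact part of this set.
\end{Lemma}

\begin{proof}
Join $\tau$ to $\tau_1$ by equivariant maps that are constant in the parameter
near the cusps and holomorphic near the other special points. Near a cone
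point, use convex combinations in the disc model centred at the fixed point.
Such local homotopies extend, because $\HH$ is contractible.

Blow up so that $Y$ dominates each $Q$. The homotopy moves the four sections in
$\text{disc}\times\CP^1$ through holomorphic sections. Cover this motion by a
fibre preserving, $\mu_r$-equivariant isotopy that is holomorphic near the
finitely many points over which $Y$ differs from $Q$. Extend the isotopy
fibrewise over the rest of the base, and pull back the structures. This is
the deformation.

Where $\tau_1$ is holomorphic, the universal family of four-pointed spheres
pulls back to an integrable structure. It agrees with ours near the special
fibres, so paragraph~\ref{fibred} applies.
\end{proof}

In particular, the pair is algebraic if some $\tau_1$ is holomorphic
everywhere. Negativity enters through the next lemma.

\begin{Lemma}\label{budget}
For a negative pair as in Lemma~\ref{prepare}, there are numbers
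$\kappa_p\geq0$, one for each special point, such that
\begin{equation}\label{eq:budget}
\frac N{12}+\sum_p\kappa_p<2
\end{equation}
and such that the following hold.
\begin{enumerate}
\item If $p$ is not a cusp, then $\kappa_p\geq1-1/r$. If $r=2$ and the main
component is in $D$, then $\kappa_p\geq3/4$.
\item Let $p$ be a cusp of width $m$ with $\kappa_p<1/2$. Then its fibre
contracts to a smooth fibre that is not in $D$. The image of $T$ meets this
fibre in two simple points and one double point. The latter is a tangency if
$m=1$ and an $A_{m-1}$-singularity otherwise.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $V=\sum c_iF_i$ be the $\Q$-divisor on the special fibres for which
$K+\frac12T+V$ vanishes on all fibre components and $(Y,\frac12T+V)$ is log
canonical, but not klt, over each special point. Thus $\max c_i=1$ on each
special fibre. If there are $s$ special points, Kodaira's canonical bundle
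formula \cite{Ko} reads
$$K+\tfrac12T+V=\bigl(s-2+\tfrac N{12}\bigr)f .$$
It holds in our setting too. Indeed, the sixth power of the fibrewise
quadratic differential with poles on $T$, normalized by the discriminant, is a
smooth nonvanishing section away from the special fibres. Its divisor is
computed near those fibres, where everything is holomorphic.

Let $m_i$ be the multiplicity of $F_i$ in its fibre. Let $e_i=1$ if
$F_i\subset D$, and $e_i=0$ otherwise. Put
$$\kappa_p=1-\max_{\pi(F_i)=p}\frac{c_i-e_i/2}{m_i}\ \geq0 .$$
Then $K+\frac12D-(\frac N{12}+\sum\kappa_p-2)f$ is a non-negative combination
of fibre components. These are non-negative on $\calN$, so negativity
gives~\eqref{eq:budget}.

For (1), the main component is the only divisor with coefficient one. So it
appears on $Y$, and $Y$ dominates the minimal resolution of $Q$. The
exceptional curves of this resolution have squares at most $-2$, so they lie
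in $D$. They correspond to weights $u,v\in\frac1r\Z_{>0}$. Their log
discrepancies for $(Q,\frac12T)$ are $u+v$, or $u+v/2$ if $T$ passes through
the singular point, which happens only for $r\leq3$. All these numbers are at
least $1/2$. So, on the minimal resolution, $K+\frac12D$ is at least the
pullback of $K_Q+\frac12T$. Further blowups preserve this inequality, since an
snc curve has multiplicity at most two. This gives $\kappa_p\geq1-1/r$. If
$r=2$, the log discrepancies remain at least $1/2$ when we add half of the main
component, which gives the second claim.

For (2), the maximum exceeds $1/2$, so some $F_i$ has $e_i=0$, $m_i=1$, and
$c_i>1/2$. If the fibre is irreducible, we are done. Otherwise $F_i$ is a
$(-1)$-curve, and the other components contract to a single point of it. Since
$D\cup F$ is snc, the image of $T$ meets $F_i$ there with intersection number
equal to its multiplicity $\mu$. Log canonicity gives $c_i+\mu/2\leq2$, so
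$\mu\leq2$. Since $p$ is a cusp, $\mu=2$.
\end{proof}

By \eqref{eq:budget}, there are at most three cone points, and at most two of
them have order three. Recall that $\PSL_2(\Z)$ preserves the Farey
tessellation of $\HH$ by ideal triangles. The stabilizer of a triangle has
order three, and that of an edge has order two.

\begin{Lemma}\label{farey}
Either there is an everywhere holomorphic $\tau_1$ as in Lemma~\ref{change},
or the following holds after a homotopy of $\tau$. There is an embedded arc $e$
from a cusp of width one to a point $p$, which maps onto a Farey edge or half
of one. There are no cusps outside $e$, the monodromy of the complement of $e$
is finite, and one of these cases occurs:
\begin{enumerate}
\item[(a)] $p$ is a cusp of width two, and there are three cone points of
order two;
\item[(b)] $p$ is a cusp of width three, and there are two cone points of
order three;
\item[(c)] $p$ is a cone point of order two, and there are two cone points of
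order three.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $N=0$, then $O$ has finite fundamental group by \eqref{eq:budget}, and we
take $\tau_1$ constant. Assume that $N>0$.

By a homotopy away from the cusps, make $\tau$ transverse to the Farey edges.
Their preimage $\Gamma\subset O$ consists of circles and of arcs that end at
cusps or at cone points of order two. A cusp of width $m$ carries $m$ ends. Each
complementary \emph{region} maps to a triangle modulo $\Z/3$. The regions have
$N$ corners in total. Since $\tau$ is holomorphic near the cusps, passing a
corner always advances us to the next side of the triangle in the positive
direction.

Suppose that an embedded path in a region has a lift whose ends map to the
same side of the triangle. Pushing its image across that side changes $\Gamma$
by a band sum. If the ends lie on different boundary circles, and one of these
has corners, we can achieve this condition by sliding that end past some
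corners. In this way we absorb all circles of $\Gamma$ into arcs. Two
obstructions may remain.

\smallskip\noindent\textbf{An arc that joins two cone points.}
A band sum with an arc between cusps removes it. This is possible unless there
is a third cone point of order two. In that case $N<6$, and there are no cone
points of order three, so the number of corners of each region is divisible by
three. Hence $N=3$, there is one region, and the other arcs are an arc $e_0$
from the third cone point to a cusp and an arc $e$ between two cusps.

If $e_0$ and $e$ share no cusp, they lie on different boundary circles, and we
can form the band sum with $e$. Otherwise the region is a triangle with sides
$e_0,e,e$, and the cusps have widths two and one. The band sum with $e$ is then
impossible only if our arc maps to the same Farey edge as $e_0$. In that event
the three cone points have the same monodromy, and we are in case (a).

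\smallskip\noindent\textbf{A region with too few corners.}
To a cone point of order three, assign $\ell\in\{1,2\}$ such that its monodromy
is the rotation by $2\pi\ell/3$. A region with $n$ corners satisfies
$n\equiv\sum\ell\pmod3$, summing over its cone points. So $n<\sum\ell$ only for
a monogon that contains two cone points with $\ell=2$. Then $N\equiv1\pmod 3$.

If there is a cone point of order two, \eqref{eq:budget} gives $N=1$, and we are
in case (c). Otherwise $N$ is even and less than eight, so $N=4$. The monogon is
bounded by a loop, and there is one more arc $e$ and one more region. If $e$
shares a cusp with the loop, we are in case (b). If not, their band sum leaves
a single region with four corners.

\smallskip

Now suppose that neither obstruction is present. Make $\tau$ a diffeomorphism
from each arc onto its edge or half-edge. Consider a region whose boundary
circles have $n_1,n_2,\ldots$ corners. Choose a rational function with poles of
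orders $n_i$, with a zero of order $\ell$ for each cone point, and with all
other zeros triple. The preimage of a large disc is a planar surface of the
same type as the region. The function defines on it an orbifold branched
covering of the triangle modulo $\Z/3$. Its monodromy in $\Z/3$ is determined by
the $n_i$ and the $\ell$. So, after rotating the boundary circles, it is
homotopic to $\tau$ relative to the boundary.

These maps fit together to a branched covering $\tau_1$, which we take equal to
$\tau$ near the cusps. It is holomorphic for the pulled back complex structure.
An isotopy of the base makes this structure agree with the given one near the
other special points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{height four}]
Only the cases (a), (b), (c) remain. We will merge the two fibres at the ends
of $e$, without changing the singularities of $D$.

By \eqref{eq:budget} and Lemma~\ref{budget}(1), the cusps have $\kappa<1/3$.
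We contract their fibres as in Lemma~\ref{budget}(2). In case (c) we have
$\kappa_p<7/12$, so $r=2$ and the main component is not in $D$. We contract that
fibre to the minimal resolution of $Q$, a chain with squares $-2,-1,-2$ whose
ends lie in $D$. It is enough to prove that the contracted pair is algebraic.

Over the disc $|t|\leq1$, and for small $\eps>0$, consider the union of the
section $z=\infty$ with the curve
$$\text{(a) } z(z^2+\eps z-t)=0,\quad\
\text{(b) } z^3=(t+\eps z)^2,\quad\
\text{(c) } z^3=t(t+\eps z).$$
Each has two special fibres, of the same types as ours.

In cases (a) and (b), our two monodromies are powers of half twists about
arcs. Their slopes are the ends of a Farey edge, so the arcs share exactly one
endpoint. In case (c) the same holds for the vanishing arc of the cusp and its
image under the rotation at $p$. So in terms of three of the four points, the
two monodromies are the braids
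$$(\sigma_1^2,\sigma_2),\qquad(\sigma_1^3,\sigma_2),\qquad
(\sigma_1\sigma_2\sigma_1,\sigma_2).$$
The same is true for the models: their total monodromy is elliptic, and a trace
computation then shows that their slopes are adjacent. By Lemma~\ref{change}, we
may assume that our pair agrees with the model over a disc around $e$. In case
(c) the model is to be blown up twice, first at the origin and then on the
strict transform of the fibre $t=0$.

Now let $\eps$ decrease to zero over $|t|\leq1/2$, with a cutoff on the
remaining annulus, where the four points stay distinct. In case (a) the node
stays a node. In case (b) the cusp stays a cusp. In case (c), use the
coordinates $u=t/z$ and $v=z^2/t$ on the blowup. The curve is $v=u+\eps$, the
$(-2)$-curve that it meets is $v=0$, and the main component $u=0$ is not in $D$.
So in all three cases the deformation of $D$ is equisingular. It is realized by
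fibred, hence tame, structures.

At $\eps=0$ there are no cusps, and the monodromy in $\PSL_2(\Z)$ is finite. We
conclude by applying Lemma~\ref{change} with $\tau_1$ constant.
\end{proof}

\section{Smallest counterexamples}\label{sec:minimal}

Suppose that Theorem~\ref{pairs} fails. Choose a counterexample $(Y,D,J)$ with
the least $b_2$ and, among these, with the fewest components. Take $J$ generic.
In this section we prove the following.

\begin{Proposition}\label{smallest}
We have $K^2=1$ and $D=Z+B$. Here $Z$ is a disjoint union of chains of
$(-2)$-curves, with eight curves in all, and $B$ is an irreducible curve in the
class $-K$.
\end{Proposition}

Put $\Delta=2K+D$. Our pair has two properties.
\begin{itemize}
\item[(I)] No ruling class has height at most four.
\item[(II)] If $A$ is a $(-1)$-curve, $H\in\calN$, and $H\cdot A=0$, then
$H\cdot\Delta\geq0$.
\end{itemize}
The first is Proposition~\ref{height four}. If the second failed, contracting $A$
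would give a smaller negative pair. That pair would be algebraic, and then so
would ours. Now take $H\in\calN$ with $H\cdot\Delta<0$ and apply (II) to
$H+(H\cdot A)A$. We get $\Delta\cdot A>0$, that is,
\begin{equation}\label{eq:three}
D\cdot A\geq3\quad\text{for every $(-1)$-curve }A .
\end{equation}

We have $b_2\geq2$. Indeed, a negative curve in $\CP^2$ has degree at most
five. If it is smooth, it is algebraic by \cite{ST}. If it is singular, blowing
up a singular point gives a ruling of height at most four.

\begin{Lemma}\label{vertex}
There are a class $H\in\calN$ with $H^2>0$, and components $C_i$ of $D$ that
form a basis of $H^\perp$, such that
$$\Delta=-H+\sum(1-b_i)C_i,\qquad 0\leq b_i<1 .$$
The class $H$ is positive on all other curves. Put $Z=\sum C_i$ and $B=D-Z$.
Each connected component of $Z$ has one of three types:
\begin{itemize}
\item[($\alpha$)] an $ADE$ configuration of $(-2)$-curves, disjoint from $B$,
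with all $b_i=0$;
\item[($\beta$)] a chain of $n$ $(-2)$-curves that meets $B$ once, in its
first curve, with $b_i=\frac{n+1-i}{n+1}$;
\item[($\gamma$)] a chain of length $n$ with squares $-3,-2,\ldots,-2$, disjoint
from $B$, with $b_i=\frac{2(n+1-i)}{2n+1}$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\omega$ be the class of a taming form. On the compact convex set
$\{x\in\calN: x\cdot\omega=1\}$, the function $\Delta$ has a minimum $m<0$. Let
$H$ be an extreme point where it is attained. If $H^2=0$, then
Lemma~\ref{isotropic} gives a ruling of height at most three. So $H^2>0$.

The curves $C_i$ orthogonal to $H$ are linearly independent and have a negative
definite intersection matrix. Near $H$, the cone $\calN$ is cut out by them, so
they span $H^\perp$. The class $\Delta-m\omega$ is non-negative on $\calN$ and
vanishes on $H$, so it is a non-negative combination of the $C_i$. Since
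$\omega\cdot C_i>0$, we have $\omega=cH-\sum h_iC_i$ with $c,h_i>0$. After
rescaling $H$, this gives the formula for $\Delta$, with $b_i<1$.

By (II), no $C_i$ is a $(-1)$-curve. So $C_i\subset D$ and $K\cdot C_i\geq0$. The
equations
$$(2K+B+\textstyle\sum b_jC_j)\cdot C_i=0$$
give $b_j\geq0$. With adjunction and $b_i<1$, they show that each $C_i$ is a
$(-2)$-curve or a $(-3)$-curve.

Passing to a subconfiguration can only decrease the solution $(b_j)$. Call a
$(-3)$-curve, or an intersection with $B$, a \emph{source}. The solution reaches
$1$ for a chain that joins two sources. It also reaches $1$ for a chain that
starts at a source and whose last curve has two further $(-2)$-neighbours. It
exceeds $1$ for a negative definite cycle. Excluding these leaves the three
types.
\end{proof}

\begin{noTitle}[\textbf{Degrees}]
Let $P=-K-\frac12\sum b_iC_i$, summing over the chains of type $(\gamma)$ only.
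It is orthogonal to $Z$, and $2P-H$ is a non-negative combination of curves. So
$P$ is a positive multiple of $H$. Define the \emph{degree} $d(C)=P\cdot C$, and
put
\begin{equation}\label{eq:k}
k=P^2=K^2+\sum_{(\gamma)}\frac n{2n+1}.
\end{equation}
A curve outside $Z$ has $K\cdot C<0$, so it is a $(-1)$-curve or has
non-negative square. The number $d(B)=-K\cdot B$ is an integer, and
\begin{equation}\label{eq:H}
0\leq d(B)<2k,\qquad H^2=(2k-d(B))^2/k .
\end{equation}
Let $(\nu_{ij})$ be the inverse of the matrix $(-C_i\cdot C_j)$. Its entries are
non-negative. For all classes $C,C'$,
\begin{equation}\label{eq:product}
C\cdot C'=\frac{d(C)d(C')}k-\sum\nu_{ij}(C\cdot C_i)(C'\cdot C_j).
\end{equation}
We write $\nu(C_i)=\nu_{ii}$ and record its values.
\begin{itemize}
\item For the $(-3)$-curve of a chain of length $n$, it is $n/(2n+1)$.
\item For a $(-2)$-curve it is $1/2$ if the curve is isolated in $Z$, and at
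least $3/5$ otherwise.
\item In types $(\alpha)$ and $(\beta)$, it is less than $1$ only at an end of
a chain of some length $n$, where it is $n/(n+1)$. If it equals $1$, the curve has
at most two neighbours in $Z$.
\end{itemize}
Finally, $H\cdot C>0$ means that
\begin{equation}\label{eq:small}
\bigl(B+\textstyle\sum b_iC_i\bigr)\cdot C<-2K\cdot C .
\end{equation}
\end{noTitle}

If $b_2=2$, then $Z$ is a section of a ruling \cite{Mc}, whose height is at most
four by \eqref{eq:small}. So $b_2\geq3$.

Let $v_i=-\sum_j\nu_{ij}C_j$, so that $v_i\cdot C_j=\delta_{ij}$. We call the ray
$H+sv_i$, $s\geq0$, the \emph{edge} of $C_i$. It leaves $\calN$ in one of two
ways: at a class of positive square that is orthogonal to a $(-1)$-curve, or at a
class of square zero. The latter has positive degree, hence is negative on $K$,
so it is a multiple of a ruling class by Lemma~\ref{isotropic}.

\begin{Lemma}\label{edge}
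We have $H^2\,\nu(C_i)<(1-b_i)^2$ for every $i$. In particular, a chain of length
$n$ forces $H^2<\frac1{n(n+1)}$ in type $(\beta)$, and $H^2<\frac1{n(2n+1)}$ in
type $(\gamma)$.
\end{Lemma}

\begin{proof}
Along the edge, $\Delta$ is negative for $s<s_0=H^2/(1-b_i)$ and vanishes at
$s_0$. By (II), the edge meets no wall of a $(-1)$-curve before $s_0$. By (I), it
does not reach square zero for $s\leq s_0$. So $H^2-s_0^2\nu(C_i)>0$.
\end{proof}

\begin{Lemma}\label{B nonzero}
$B\neq0$.
\end{Lemma}

\begin{proof}
Suppose that $B=0$, so $H^2=4k$. If there is no chain of type $(\gamma)$, then
$k\geq1$, contrary to Lemma~\ref{edge}. So let $n$ be the largest length of such a
chain. Then
\begin{equation}\label{eq:tiny}
4k<\frac1{n(2n+1)} .
\end{equation}
By \eqref{eq:k}, $K^2<0$. We will show that $K^2\geq-1$.

Let $A$ be a $(-1)$-curve of least degree $a$. We claim that every curve $C$
outside $Z$ has degree at least $a$. Indeed, bring $P+\eps\omega$ to reduced form,
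and let $E$ be the last exceptional divisor of the resulting basis. The curve $C$
has $c_1(C)\geq1$, and it is exceptional or non-negative on all curves. So it is
one of the exceptional divisors, or McDuff's lemma \cite[Lemma~4.1]{KK} applies to
it. In both cases its area is at least that of $E$. An effective representative of
$E$ contains such a curve, so it is irreducible. Thus
$(P+\eps\omega)\cdot C\geq d(E)\geq a$, and we let $\eps\to0$.

Suppose that $A$ meets a connected component of $Z$ more than once. Let $R$ be the
sum of $A$ and a path in $Z$ between two of the intersections. Then $G=K+R$ is
non-negative on $A$ and on all the $C_i$. By paragraph~\ref{generic}, $G$ is
effective. Its degree is less than $a$, so it is supported on $Z$, and negative
definiteness gives $G=0$. But then $Z\cdot A=2$, contrary to \eqref{eq:three}.

So $A$ meets three disjoint curves $C_1,C_2,C_3$, once each. By \eqref{eq:small},
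at most two of them are $(-3)$-curves. The class
$$G=K+2A+C_1+C_2+C_3$$
is orthogonal to $A,C_1,C_2,C_3$, so it is effective. Its degree is less than
$2a$, so it contains at most one curve outside $Z$, counted with multiplicity.
The class $A+\sum_{i=1}^3C_i/|C_i^2|$ belongs to $\calN$, has positive square, and is
orthogonal to $G$. So that curve is a $(-1)$-curve. Hence $K\cdot G\geq-1$, which
gives $K^2\geq-1$.

Thus $K^2=-1$, and by \eqref{eq:k} there are at least three chains of type
$(\gamma)$. If $n=1$, then $k\geq1/3$. If $n\geq2$, then
$k\geq\frac25+\frac23-1=\frac1{15}$. Both contradict \eqref{eq:tiny}.
\end{proof}

By \eqref{eq:H}, we now have $k>1/2$. Also, the negative pair $(Y,Z,J)$ has fewer
components than ours, so it is algebraic. Contracting $Z$ in an algebraic model
gives a log del Pezzo surface of Picard rank one. By \cite[9.2]{KM}, the local
fundamental groups $G_p$ of such a surface satisfy
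\begin{equation}\label{eq:BMY}
\sum_p\bigl(1-1/|G_p|\bigr)\leq3 .
\end{equation}

\begin{Lemma}\label{no gamma}
There is no chain of type $(\gamma)$.
\end{Lemma}

\begin{proof}
Take a longest such chain, of length $n$. Let $C$ be its $(-3)$-curve, and put
$x=n/(2n+1)$.

Suppose that the edge of $C$ ends at a ruling class $f$, and let $h=C\cdot f$. Then
\eqref{eq:product} gives $k=(2-xh)^2/(xh^2)$, with $2-xh>0$. Since $k>1/2$, we get
$h\leq2$. By \eqref{eq:small}, $B\cdot f+2xh<4$. So the height $h+B\cdot f$ is at
most four, contrary to (I).

So the edge ends at the wall of a $(-1)$-curve $A$. This curve meets our chain, so
it is not in $B$. The configuration $A+(Z-C)$ is negative definite, so $A$ meets
the $(-2)$-curves at most once in total. By \eqref{eq:three} and \eqref{eq:small},
$A$ meets exactly one $(-2)$-curve $C_1$, and one of two cases occurs.

\smallskip\noindent\textbf{Case 1: $B\cdot A=0$, and $A$ meets the
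$(-3)$-curves twice.}
Then $d(A)\leq1/3$, so the sum in \eqref{eq:product} for $A\cdot A$ equals
$1+d(A)^2/k<11/9$. This forces the three neighbours $C_1,C,C'$ of $A$ to be distinct
and isolated in $Z$. Then $k=2/3$, $d(B)=1$, and $H^2=1/6$.

The class $K+2A+C_1+C+C'$ is effective, has degree zero, and is non-negative on the
components of $Z$. So it vanishes, and $K^2=0$. The lattice spanned by $A,C_1,C,C'$
contains $K$ and has discriminant three. Its orthogonal complement is even, of
rank six and discriminant three, so it is $E_6$. The six remaining curves of $Z$
therefore have type $E_6$, $A_5+A_1$, or $3A_2$. The last two violate
\eqref{eq:BMY}. In the first, the central curve has $\nu=6$, which violates
Lemma~\ref{edge}.

\smallskip\noindent\textbf{Case 2: $B\cdot A=1$, and $A$ meets the
$(-3)$-curves once.}
By \eqref{eq:small}, the coefficient $b$ of $C_1$ is less than $1/3$. Suppose that
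the $(-3)$-neighbour is not $C$. Then $C_1$ lies in our chain. Negative
definiteness forces $n=2$, so $b=2/5$, a contradiction.

So the neighbour is $C$, and $b<1/(2n+1)$. By the maximality of $n$, the curve $C_1$
does not lie in a chain of type $(\gamma)$. By negative definiteness, it is the end
of a chain $C_1,\ldots,C_r$ of $(-2)$-curves.

Suppose that this chain has type $(\alpha)$. Denote our chain by
$C=C_1',\ldots,C_n'$. The end of the edge is a positive multiple of
$$\sum_{i=1}^n\frac{n+1-i}n\,C_i'+(r+1)A+\sum_{i=1}^r(r+1-i)C_i .$$
The product of this class with $\Delta$ is $-1/n$, contrary to (II).

So $B$ meets $C_r$, $b=1/(r+1)$, and $r\geq2n+1$. The class $C+3A+2C_1+C_2$ is a
ruling class. If $n=1$, its height is four. So $n\geq2$. Applying
\eqref{eq:product} to $A\cdot A$ and to $A\cdot B$, with $d(A)=1-x$, we get
$$k=\frac{(1-x)^2}{x-\frac1{r+1}},\qquad d(B)=\frac{(n+1)(r+2)}{nr-n-1}.$$
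For $r\geq2n+1$, the second expression lies in $(1,3]$. It is an integer only for
$(n,r)=(2,5),(2,12),(3,8)$. The corresponding values of $k$ are
$\frac{54}{35},\frac{39}{35},\frac{36}{35}$. If $n=2$, then $15k$ is an integer by
\eqref{eq:k}, which excludes the first two. For the third, \eqref{eq:k} requires at
least four chains of length two. Each has $|G_p|=5$, contrary to \eqref{eq:BMY}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{smallest}]
Now $P=-K$, and $k=K^2$ is an integer between one and seven.

\smallskip\noindent\textbf{Suppose that $\mathbf{k\geq2}$.}
An exceptional class contains a curve $A$ of degree one. By the Hodge index
theorem and adjunction, $A$ is a $(-1)$-curve. By \eqref{eq:small} and
\eqref{eq:three}, $B\cdot A\leq1$ and $Z\cdot A\geq2$. The curve $A$ meets no connected
component of $Z$ twice, since otherwise the class $K+R$ from the proof of
Lemma~\ref{B nonzero} would be effective of degree $1-k<0$. So, by
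\eqref{eq:product}, the values of $\nu$ on the neighbours of $A$ add up to $1+1/k$.

By \eqref{eq:H}, $H^2\geq1/k$. So Lemma~\ref{edge} allows a chain of type $(\beta)$
and length $n$ only if $k>n(n+1)$. If $k=7$, then $Z$ consists of two disjoint
curves. Hence all chains of type $(\beta)$ have length one, and there are none if
$k=2$.

For two neighbours $C_1,C_2$ of $A$, the ruling class $C_1+2A+C_2$ has height
$$2\,D\cdot A-4+\beta_1+\beta_2,\qquad\beta_i=(D-C_i)\cdot C_i .$$
If $A$ has three neighbours, then $k=2$, they are isolated, $\beta_i=0$, and
$D\cdot A\leq4$. If it has two, then $D\cdot A=3$. In that case either both have
$\nu<1$, so $\beta_1,\beta_2\leq1$, or $k=2$ and their values are $\frac12$ and $1$, so
$\beta_1=0$ and $\beta_2\leq2$. The height is always at most four, contrary to (I).

\smallskip\noindent\textbf{Suppose that $\mathbf{k=1}$.}
Then $d(B)=1$, so $B$ is irreducible. Let $\theta$ be the highest root of a connected
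component of $Z$. The class $G=-K-\theta$ is effective, has degree one and square
$-1$, and is non-negative on the components of $Z$. Write $G=A+R$, with $A$
irreducible and $R$ supported on $Z$. Then $G\cdot A<0$, so $A$ is a $(-1)$-curve and
$A\cdot R=0$. Then $R^2=G\cdot R\geq0$, so $R=0$. Now \eqref{eq:three} reads
$$1-B\cdot\theta-Z\cdot\theta\geq3 .$$
The number $-Z\cdot\theta$ is two in type $A$ and one in types $D$ and $E$. So every
connected component of $Z$ is a chain and is disjoint from $B$. Hence $B$ is
proportional to $P$, and its class is $-K$.
\end{proof}

\section{Anticanonical curves}\label{sec:anticanonical}

We finish the proof of Theorem~\ref{pairs} by showing that the pair of
Proposition~\ref{smallest} is algebraic after all. The argument adapts Sikorav's
proof for plane cubics \cite{Si}. By adjunction, $B$ is a torus, a sphere with a
node, or a sphere with a cusp.

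\begin{Lemma}
The curve $B$ has no cusp.
\end{Lemma}

\begin{proof}
The components of $Z$ span a proper sublattice of finite index in
$K^\perp=E_8$. So $Y\smallsetminus Z$ has a nontrivial finite connected cover. By
Lemma~\ref{paths}, it extends to a closed manifold $Y'$ with a tame structure.

A sphere with a cusp is simply connected. So it would lift to at least two disjoint
curves $B'$ with $B'\cdot B'=1$ and $K_{Y'}\cdot B'=-1$. Then $b_2^+(Y')\geq2$, so
$K_{Y'}$ is effective by Taubes' theorem \cite{Ta}. This is impossible, because $B'$
is non-negative on all curves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pairs}]
The pair $(Y,Z,J)$ is algebraic. Let $J_s$ be a path from $J$ to an integrable
structure $J_1$ for which $Z$ stays holomorphic. By Lemma~\ref{linear}, we may
assume that a neighbourhood of $Z$ is a fixed toric model. So $J_s$ descends to the
orbifold $X$ obtained by contracting $Z$.

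For every $s$, a curve outside $Z$ is a multiple of $-K$ minus a non-negative
combination of the $C_i$. Since its area is positive, so is its degree. Hence a
$J_s$-holomorphic cycle in the class $-K$ has the form $C+R$, with $C$ irreducible and
$R$ supported on $Z$. If $R=0$, then $C$ is disjoint from $Z$ and has arithmetic genus
one. Otherwise $C^2=1+R^2$. Then $C$ is a $(-1)$-curve, $R$ is one of the chains, and
$C$ meets its two ends.

Consider the following degeneracies: a cusp of $C$, a tangency of $C$ with $R$, and a
point of $C$ at a node of $R$. They do not occur for $J_1$. Indeed, the anticanonical
pencil of $J_1$ defines an extremal rational elliptic surface whose reducible fibres
all have type $A$, and such surfaces are semistable \cite{MP}. The degeneracies have
codimension two, so a small perturbation of the path avoids them for all $s$. The
curve $B$ survives the perturbation of $J_0$, by automatic transversality \cite{HLS}.

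Let $\calM$ be the space of pairs of a parameter $s$ and a $J_s$-holomorphic cycle in
the class $-K$. It is compact by Gromov's theorem. In $X$, each cycle is an embedded
torus or a sphere with one node, and the node may be at an orbifold point. The tori
have normal bundles of degree $1$. The spheres have normal bundles of degree $-1$ in
$Y$. So all of them are automatically regular \cite{HLS}.

It follows that the tori form a three-manifold that submerses to $[0,1]$. Near a nodal
sphere, the gluing theorem identifies $\calM$ with the product of an interval and a
disc of smoothing parameters. For ordinary nodes see \cite{Si}; at an orbifold point
one glues equivariantly in the uniformizing chart \cite{CR}. Therefore
$\calM\to[0,1]$ is a bundle of closed surfaces, in which the nodal curves form finitely
many disjoint sections.

So $B$ extends to a path of $J_s$-holomorphic curves $B_s$ that are disjoint from $Z$
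and are all smooth or all nodal. In the nodal case, blow up the moving node as in
Lemma~\ref{paths}. Extending the isotopy of curves to an ambient isotopy, we conclude
that $(Y,Z+B,J)$ is algebraic. Thus there is no counterexample.
\end{proof}

\section{Orbifolds and group actions}\label{sec:actions}

It remains to pass from pairs to the two theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{orbifolds}]
The singular set $\Sigma$ consists of symplectic surfaces with cyclic isotropy and of
finitely many other points. Take equivariant Darboux charts at these points and the
standard symplectic normal form along the surfaces. This gives a compatible $J$ that
is integrable near $\Sigma$.

Near $\Sigma$, the underlying space of $X$ is then a normal complex surface. Let $Y$ be
a resolution in which the preimage $D$ of $\Sigma$ is snc. Let $H\in H^2(Y;\R)$ be the
pullback of $[\omega]$. Invariant local K\"ahler potentials for $\omega$ descend to
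continuous strictly plurisubharmonic functions. Smooth them near $\Sigma$ by
Richberg's method \cite{Va}, and add a small multiple of the curvature of a relatively
ample exceptional divisor. We obtain forms on $Y$ that tame $J$ and whose classes
converge to $H$.

The orbifold canonical class is the canonical class of the underlying space plus
$\sum(1-1/n_i)\Sigma_i$, where $n_i\geq2$ is the order of the isotropy along the surface
$\Sigma_i$. Since $H$ vanishes on the exceptional curves,
$$H\cdot(2K+D)\leq-2\,c_1^{\rm orb}\cdot[\omega]<0 .$$
In particular, $K$ is negative on a symplectic class. Since $b_1(Y)=0$, the manifold $Y$
is rational \cite{Liu,OO}. So $(Y,D,J)$ is a negative pair, and Theorem~\ref{pairs} gives
a path $J_s$ that ends at an integrable structure.

We now return to $X$. Over each chart $U/\Gamma$ of $X$, the space $U$ determines a
$\Gamma$-cover of an open subset of $Y$, branched along $D$. Its minimal resolution is an
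iterated equivariant blowup of $U$. These fit together to an orbifold $\widetilde X$. The
constructions of Lemmas~\ref{tame} and~\ref{paths} are local near $D$ and equivariant. So
they lift $J_s$ to a path of tame structures on $\widetilde X$, and then blow it down to a
path of tame structures on $X$.

This path starts at $J$ and ends at a complex structure. The underlying complex surface
has quotient singularities and a projective resolution. So it is projective, and the
orbifold has a K\"ahler form. A path of taming forms joins $\omega$ to this form. If
$b_2=1$, rescale the path so that its cohomology class is constant, and apply Moser's
method.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{actions}]
Choose an invariant compatible $J$. We show, by induction on $b_2$, that $J$ can be joined
to an integrable structure through invariant tame structures.

If $c_1\cdot[\omega]>0$, apply the preceding proof to the orbifold $M/G$. This covers all
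cases with $b_2\leq9$. Otherwise, bring $[\omega]$ to reduced form. The exceptional classes
of minimal area are represented by $(-1)$-curves \cite[Remark~3.9]{KK}, and $G$ permutes
these curves. By \cite[Corollary~3.19]{KK}, there are two possibilities.

In the first, these curves are pairwise disjoint. Make $J$ integrable near them, contract
them, and apply the induction hypothesis. Then blow up the resulting path by
Lemma~\ref{paths}.

In the second, they are the components of all the singular fibres of a ruling
$\pi\colon M\to S^2$, which is therefore $G$-invariant. Make $J$ integrable near these
fibres, and let $\omega'$ be an invariant taming form. If $\sigma$ is an invariant area form
on $S^2$, then $\omega'+t\pi^*\sigma$ tames $J$ for all $t\geq0$. For large $t$ its product
with $c_1$ is positive, and we are in the case already treated.

The resulting complex surface is rational, so it has an invariant K\"ahler form, and
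invariant taming forms join $\omega$ to it. Finally, suppose that $H^2(M;\R)^G$ is
one-dimensional. Rescaling and the equivariant Moser method show that $\omega$ is itself
K\"ahler. Since $c_1$ is a positive multiple of $[\omega]$, the surface is del Pezzo.
\end{proof}

\end{document}
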